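\documentclass[10pt,journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}

\let\P\relax
\DeclareMathOperator\P{\textsf{P}}
\DeclareMathOperator\E{\textsf{E}}
\DeclareMathOperator\Bin{Bin}
\newcommand{\e}{\epsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\begin{document}

\title{On the Failure Probability of Large Coalitions\\ in Collective Coin Flipping}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper studies one-round collective coin flipping, introduced by Ben-Or and Linial, in which a bit is computed from $n$ independent messages and a coalition chooses its messages after seeing all the others. For one-bit messages, the Kahn--Kalai--Linial theorem gives a coalition of $\delta n$ players that controls the outcome except with polynomially small probability. Chor conjectured that this probability can be made exponentially small. Bourgain, Kahn, and Kalai showed that it cannot be improved beyond polynomial when the target outcome is prescribed. We show that the answer changes when the coalition may pick the target, as it may in coin flipping. For every protocol and every message length, some coalition of $\delta n$ players forces some outcome except with probability $\exp(-n^{c\delta})$, where $c>0$ is an absolute constant. Conversely, we construct protocols showing that the failure probability can be as large as $\exp(-n^{O(\delta)})$, and that Chor's exponential bound holds in this setting if and only if $\delta>1/3$. For $q$-ary messages the threshold is $(q-1)/(2q-1)$, and above it we find the exact exponent. It follows that the coalition size needed for failure probability $\e$ is $\Theta(n\log\log(1/\e)/\log n)$ whenever $\log^5n\le\log(1/\e)\le n$.
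\end{abstract}

\section{Introduction}

Collective coin flipping in the full-information model was introduced by Ben-Or and Linial~\cite{BL}. In a one-round protocol, each of $n$ players announces a random message, and the outcome is a Boolean function of the messages. Kahn, Kalai, and Linial (KKL)~\cite{KKL} proved that for one-bit messages, $o(n)$ players can control the outcome with probability tending to one. Friedgut~\cite{Fr04} conjectured the same for messages of any length. This was recently proved by Chattopadhyay and Gurumukhani~\cite{CG}; see also~\cite{Fr26}.

A coalition of $\delta n$ players therefore rarely fails, and the question is how rarely. The question has two forms.
\begin{itemize}
\item \emph{Prescribed target.} The function is balanced and the coalition must produce the outcome $1$. The KKL theorem gives a polynomially small failure probability, and Chor conjectured in 1989 that it can be made exponentially small. Bourgain, Kahn, and Kalai~\cite{BKK} disproved the conjecture and showed that the polynomial order is correct for every $\delta<1/2$.
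\item \emph{Free target.} The adversary selects the target together with the coalition. This is the form relevant to coin flipping, since a coin is broken once it can be forced in either direction. The counterexamples in~\cite{BKK} do not apply here, because $O(\log n)$ players can force them to $0$ with certainty.
\end{itemize}

This paper is concerned with the second form. To our knowledge, nothing was known about it beyond the polynomial bound of KKL and the exponentially small guarantee of majority voting. We show that for $\delta\le1/3$ neither has the right order, and the answer is a stretched exponential. For $\delta>1/3$ the answer is exponential, as in Chor's conjecture, and we determine the exponent.

Our protocols come from coding with side information. The honest players follow no strategy, but we may count the lucky messages that defeat a coalition as if an encoder who knows the coalition had produced them. Our general attack uses a minimizer of relative entropy to replace each lucky event by a small set of players, and the minimax theorem to combine these sets.

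Section~\ref{sec:formulation} defines the problem and lists the known bounds. Section~\ref{sec:lower} gives two protocols, which yield the tournament lower bound and the tribes lower bound on the failure probability. Section~\ref{sec:upper} proves the upper bounds and compares them with the lower bounds. Two standard facts are proved in the appendices.

We write $[n]=\{1,\ldots,n\}$ and identify a binary vector with its support. The product $\mathrm{Bern}(p)$ measure is $\mu_p$, relative entropy is $D(\cdot\|\cdot)$, and its binary version is $d(\cdot\|\cdot)$. Logarithms are natural unless a base is shown. The symbols $c,C,c_1,C_1,\ldots$ denote positive absolute constants, and $n$ is assumed sufficiently large.

\section{Problem Formulation and Known Results}
\label{sec:formulation}

\subsection{One-Round Coin Flipping}

A protocol with alphabet size $q\ge2$ is a function $f:[q]^n\to\{0,1\}$. Given a coalition $S\subseteq[n]$, the honest players send a uniformly distributed $x\in[q]^{[n]\setminus S}$, and the coalition then chooses $z\in[q]^S$. We say that $x$ \emph{secures} $b$ if $f(x,z)=b$ for all $z$, and define
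\[
P_b(f,S)=\P\{x\text{ secures }b\}.
\]
Thus $P_b(f,S)$ is the probability that $S$ fails to force the outcome $1-b$. It is nonincreasing in $S$. The \emph{optimal failure probability} is
\[
\e_q(n,k)=\max_f\ \min_{|S|=k}\ \min_{b\in\{0,1\}}P_b(f,S).
\]
A lower bound on $\e_q(n,k)$ is a protocol, and an upper bound is an attack on all protocols. Unless stated otherwise, $\delta=k/n$.

The following standard reduction (cf.~\cite{BL,BKKKL}) is proved in Appendix~\ref{app:monotone}.

\begin{lemma}
\label{lem:monotone}
The maximum in the definition of $\e_q(n,k)$ is attained by a function that is nondecreasing in each coordinate.
\end{lemma}

\subsection{Prior Work}

The following results are known for fixed $0<\delta<1/2$.
\begin{itemize}
\item Majority lower bound: majority voting gives $\e_2(n,k)\ge e^{-O(n)}$. The Ajtai--Linial function~\cite{AL} resists coalitions of size $o(n/\log^2n)$, which is below the range considered here.
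\item KKL upper bound~\cite{KKL} (see also~\cite{BKK}): $\e_2(n,k)\le n^{-\Omega(1)}$.
\item Upper bound for arbitrary alphabets~\cite{CG}: for each fixed $\e>0$, a coalition of size $O(n/\sqrt{\log n})$ fails with probability at most $\e$. Hence $\e_q(n,k)\to0$ uniformly in $q$.
\item Prescribed target~\cite{BKK}: for $q=2$ there is a balanced $f$ with $P_0(f,S)\ge n^{-O(1)}$ for all $|S|=k$. Hence a superpolynomial upper bound on $\e_2(n,k)$ must use the freedom to choose the target.
\end{itemize}

\section{Lower Bounds}
\label{sec:lower}

In both protocols below, the outcome is decided by rare patterns in the messages, and there are so many possible patterns that some remain available against any coalition. Subsection~\ref{sec:tournament} gives a bound that is exponentially tight for large coalitions. Subsection~\ref{sec:tribes} gives a better bound for small coalitions.

\subsection{Tournament Lower Bound}
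\label{sec:tournament}

\begin{theorem}[Tournament lower bound]
\label{thm:tournament}
Let $n^{-1/8}\le\gamma\le1$ and $m=\lceil16\sqrt n/\gamma^2\rceil$. For all $q$ and $k$,
\begin{equation}
\e_q(n,k)\ge q^{-m}\,\P\{\Bin(n-k,1/q)\le n-2k-3\gamma n\}.
\label{eq:tournament}
\end{equation}
\end{theorem}

\begin{IEEEproof}
We describe an encoder that knows $S$ and changes at most $m$ honest messages so as to secure a given bit $b$. This is the setting of codes for localized errors~\cite{BGP,ABP}. As in Gelfand--Pinsker coding~\cite{GP}, each bit has a subcodebook, from which the encoder selects a codeword suited to what it knows. The coalition can forge codewords, but the encoder can list the possible forgeries in advance. It selects a codeword that beats all of them in a random tournament, as in Erd\H{o}s's solution of Sch\"utte's problem~\cite{Erdos}.

\smallskip
{\it Codebook generation:} Let $s=\lceil\sqrt n\rceil$. Take disjoint index sets $\mathcal C(0)$ and $\mathcal C(1)$, each of size $2^{4s}$. For each index $l$, draw a codeword of $m$ independent uniform elements of $[n]$. Let $I_l$ be the set of its entries, and let $\phi_l(U)$ be the fraction of its $m$ entries that lie in $U\subseteq[n]$. For each pair of indices, toss a fair coin to decide which one \emph{beats} the other.

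With probability tending to one, the following hold.
\begin{enumerate}
\item[(a)] For each $U\subseteq[n]$, fewer than $s$ indices $j$ have $\phi_j(U)\ge|U|/n+\gamma$.
\item[(b)] For all $j\ne l$, $\phi_j(I_l)<\gamma$.
\item[(c)] For each $b$ and each set $L$ of at most $2s$ indices, some $l\in\mathcal C(b)\setminus L$ beats every index in $L$.
\end{enumerate}
Indeed, by Hoeffding's inequality and the union bound, (a) fails with probability at most $2^n2^{(4s+1)s}e^{-2\gamma^2ms}$. Since $|I_l|/n\le m/n\le\gamma/2$, (b) fails with probability at most $2^{8s+2}e^{-\gamma^2m/2}$. Both bounds tend to zero because $\gamma^2m\ge16\sqrt n$. For (c) it suffices to consider $|L|=2s$, so it fails with probability at most
\[
2\cdot2^{(4s+1)2s}\,(1-2^{-2s})^{2^{4s}-2s}\to0.
\]
Fix a codebook and a tournament satisfying (a)--(c).

\smallskip
{\it Decoding:} For $y\in[q]^n$, let $U(y)=\{i:y_i=q\}$ and form the list
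\[
\mathcal L(y)=\{j:\phi_j(U(y))\ge1-\delta-\gamma\}.
\]
An index in the list that beats all the others in the list is the \emph{winner}. There is at most one. Set $f(y)=b$ if the winner lies in $\mathcal C(b)$, and define $f(y)$ arbitrarily if there is no winner.

\smallskip
{\it Encoding:} Fix $b$ and $|S|=k$. Call $x\in[q]^{[n]\setminus S}$ \emph{light} if at most $n-2k-3\gamma n$ of its entries equal $q$. For light $x$, the set $U=S\cup\{i\notin S:x_i=q\}$ has size at most $(1-\delta-3\gamma)n$. By (a), the set
\[
L=\{j:\phi_j(U)\ge1-\delta-2\gamma\}\cup\{j:\phi_j(S)\ge\delta+\gamma\}
\]
has at most $2s$ elements. Choose $l$ as in (c), and obtain $x'$ from $x$ by writing $q$ in all positions of $I_l\setminus S$.

\smallskip
{\it Analysis of the failure probability:} For any $z$, the word $y=(x',z)$ satisfies $I_l\setminus S\subseteq U(y)\subseteq U\cup I_l$. Since $l\notin L$, we have $\phi_l(U(y))>1-\delta-\gamma$, so $l\in\mathcal L(y)$. By (b), any other $j\in\mathcal L(y)$ satisfies
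\[
\phi_j(U)\ge\phi_j(U(y))-\phi_j(I_l)>1-\delta-2\gamma
\]
and thus belongs to $L$. Therefore $l$ is the winner for every $z$, and $x'$ secures $b$. In particular $x'$ determines $l$, so at most $q^m$ light words are mapped to the same $x'$. This proves~\eqref{eq:tournament}.
\end{IEEEproof}

\begin{remark}
\label{rem:balanced}
If $q=2$, $\delta\le1/3$, and $\gamma\le1/12$, the protocol can be made exactly balanced. Indeed, $1-\delta-\gamma\ge1/2+\gamma$. Averaged over codebooks, the fraction of words with a nonempty list is then at most $e^{-\gamma^2n/2}+2^{4s+1}e^{-\gamma^2m/2}\to0$. We may thus require, along with (a)--(c), that this fraction be at most $1/2$, and use the remaining words to balance $f$.
\end{remark}

\subsection{Tribes Lower Bound}
\label{sec:tribes}

The next protocol is a threshold version of the Ajtai--Linial construction~\cite{AL}, which is built from the tribes function of~\cite{BL}.

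\begin{theorem}[Tribes lower bound]
\label{thm:tribes}
For all $q$ and all $k\le n/4$,
\[
\e_q(n,k)\ge\exp\bigl(-C_1n^{9\delta}\log^4n\bigr).
\]
\end{theorem}

\begin{IEEEproof}
Call the largest $\lceil q/2\rceil$ symbols \emph{high}. A uniform symbol is high with probability $\theta\in[1/2,2/3]$. Let $\pi=(1-\delta)\theta\in[3/8,2/3]$ and $M=\lfloor n/\log^2n\rfloor$, and let $w$ be the largest integer with $M\pi^w\ge\log^2n$. Then
\begin{equation}
\log^2n\le M\pi^w\le3\log^2n,\qquad \tfrac12\log n\le w\le\log_{3/2}n.
\label{eq:w}
\end{equation}

\smallskip
{\it Codebook generation:} A \emph{test} is formed by drawing $Mw$ players without replacement and dividing them, in order, into $M$ \emph{tribes} of size $w$. Generate $n^2$ independent tests.

Fix $|S|=k$. Given the earlier draws, each draw lies in $S$ with probability $\delta+O(1/\log n)$. Since $w=O(\log n)$ and $\delta+(1-\delta)\theta\le(1+\delta)\theta$, the number $h$ of honest members of a tribe satisfies, conditionally on the earlier tribes,
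\[
\P\{h=w\}\ge c_2(1-\delta)^w,\qquad \P\{h=0\}\le C_24^{-w},\qquad \E[\theta^h]\le C_2(1+\delta)^w\theta^w,
\]
where $c_2\le1$. Define
\[
\lambda=c_2M(1-\delta)^w,\qquad B=4C_2M(1+\delta)^w\theta^w,\qquad t=\lceil16n/\lambda\rceil.
\]
Note that $c_2\log^2n\le\lambda\le n$.

Call a test \emph{weak} for $S$ if fewer than $\lambda/2$ of its tribes are entirely honest. By the Chernoff bound, this has probability at most $e^{-\lambda/8}$. The probability that at least $t$ tests are weak is thus at most $(n^2e^{-\lambda/8})^t\le e^{-n}$.

Call a test \emph{usable} for $S$ if each of its tribes has $h\ge1$ and the sum of $\theta^h$ over its tribes is at most $B$. By~\eqref{eq:w}, $M4^{-w}\le3(2/3)^w\log^2n\to0$. By Markov's inequality, a test is therefore usable with probability at least $1/2$. Since $t\le n^2/4$, the probability that fewer than $t$ tests are usable is at most $e^{-n^2/8}$.

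By the union bound over $S$, we can fix the tests so that every $S$ of size $k$ has fewer than $t$ weak tests and at least $t$ usable tests.

\smallskip
{\it Decoding:} A test is \emph{silent} on $y$ if each of its tribes contains a symbol that is not high. Set $f(y)=0$ if at least $t$ tests are silent, and $f(y)=1$ otherwise.

\smallskip
{\it Analysis of the failure probability:} A test that is not weak contains an entirely honest tribe with only high symbols, except with probability at most $e^{-\lambda\theta^w/2}\le e^{-(c_2/2)\log^2n}$. If every such test contains one, then fewer than $t$ tests can be silent, whatever the coalition sends. Hence $P_1(f,S)\ge1/2$.

Next fix $t$ usable tests. The outcome $0$ is secured if each of their tribes has an honest member whose symbol is not high. These events are decreasing, and $1-u\ge e^{-2u}$ for $0\le u\le2/3$. By Harris's inequality~\cite{Harris},
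\[
P_0(f,S)\ge\prod_{\text{tribes}}(1-\theta^h)\ge e^{-2tB}.
\]
Finally, $t\le17n/\lambda$, so by~\eqref{eq:w},
\[
tB=O\left(n\pi^w\Bigl(\frac{1+\delta}{(1-\delta)^2}\Bigr)^w\right)=O(n^{9\delta}\log^4n).
\]
Here we used $w\le2.5\log n$ and $\log(1+\delta)-2\log(1-\delta)\le3.4\,\delta$ for $\delta\le1/4$.
\end{IEEEproof}

\section{Improved Upper Bounds}
\label{sec:upper}

We now prove the main result, which replaces the polynomial bound of KKL by a stretched exponential for every alphabet size. We also give a simple bound that matches Theorem~\ref{thm:tournament} for large coalitions.

\begin{theorem}
\label{thm:upper}
For all $q$ and all $k\ge Cn\log\log n/\log n$,
\begin{equation}
\e_q(n,k)\le\exp(-n^{c\delta}).
\label{eq:main}
\end{equation}
Moreover, for all $q$ and $k$,
\begin{equation}
\e_q(n,k)\le\P\{\Bin(n-k,1/q)<n-2k\}.
\label{eq:binomial}
\end{equation}
\end{theorem}

The proof of~\eqref{eq:main} uses two lemmas on the binary cube. The first says that a rare increasing event becomes likely once the bias is raised slightly and a few coordinates are fixed. The number of fixed coordinates does not depend on the dimension.

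\begin{lemma}
\label{lem:fix}
Let $0<\eta\le1/12$, $K\ge1$, and
\begin{equation}
m=(K/\eta^{11})^{21/\eta}.
\label{eq:m}
\end{equation}
If $A\subseteq\{0,1\}^N$ is increasing and $\mu_{1/2-3\eta}(A)\ge e^{-K}$, then there is a set $T\subseteq[N]$ with $|T|\le m$ such that $\P\{W\cup T\in A\}\ge3/4$ for $W\sim\mu_{1/2}$.
\end{lemma}

\begin{remark}
Related statements about sets of small measure were conjectured in~\cite{KK} and studied in~\cite{BKK,KLLM}. We need one that applies to stretched exponentially small measure, and we do not optimize it.
\end{remark}

\begin{IEEEproof}
We construct a distribution on $A$ that is close to a product measure in relative entropy and is itself hypercontractive. We then show that, outside a small set of coordinates, it is dominated by the uniform measure with high probability.

\smallskip
{\it Choice of the distribution:} Let $P$ be the law of nested random sets $X\subseteq Y\subseteq Z\subseteq[N]$, independent across coordinates, with marginals $\mu_{1/2-3\eta}$, $\mu_{1/2-2\eta}$, and $\mu_{1/2-\eta}$. Under $P$, $X\to Y\to Z$ is a Markov chain. Appendix~\ref{app:hyper} deduces from hypercontractivity that every pmf $Q$ on the support of $P$ satisfies
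\begin{equation}
D(Q\|P)\ge\Bigl(\frac12+\frac\eta9\Bigr)D(Q_Y\|P_Y)+\frac12D(Q_Z\|P_Z).
\label{eq:hyper}
\end{equation}
Let $\sigma=\eta/20$, $\alpha=(1-\sigma)(1/2+\eta/9)$, and $\beta=(1-\sigma)/2$. Then $\alpha<0.51$, $\beta<1/2$, and $\alpha+\beta\ge1+\sigma$. From now on, let $Q$ minimize
\[
J(Q)=D(Q\|P)-\alpha D(Q_Y\|P_Y)-\beta D(Q_Z\|P_Z)
\]
over all pmfs on $\Omega=\{(x,y,z):x\in A,\ x\subseteq y\subseteq z\}$. Conditioning $P$ on $X\in A$ shows that $J(Q)\le K$, while~\eqref{eq:hyper} gives $J(Q)\ge\sigma D(Q\|P)$. Thus
\begin{equation}
D(Q\|P)\le20K/\eta.
\label{eq:D}
\end{equation}

The minimizer is positive on $\Omega$. To see this, suppose that $Q(x,y,z)=0$ at a point of $\Omega$ with $Q_Y(y)>0$ or $Q_Z(z)>0$. Mixing in a mass $t$ at this point changes $J$ by $a\,t\log t+O(t)$ with $a\in\{1,1-\alpha,1-\beta\}$, which is negative for small $t$. So the support contains every point of $\Omega$ that shares its $y$ or its $z$ with a point of the support. Passing through $z=[N]$, we reach all of $\Omega$.

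Write $u=Q_Y/P_Y$ and $v=Q_Z/P_Z$. The Lagrange condition now gives, for some constant $\kappa>0$,
\begin{equation}
Q(x,y,z)=\kappa\,P(x,y,z)\,u(y)^\alpha v(z)^\beta\qquad\text{on }\Omega.
\label{eq:lagrange}
\end{equation}
It follows from~\eqref{eq:lagrange} that every pmf $Q'$ on $\Omega$ satisfies
\[
D(Q'\|Q)-\alpha D(Q'_Y\|Q_Y)-\beta D(Q'_Z\|Q_Z)=J(Q')-J(Q)\ge0.
\]
Take $Q'$ to be $Q$ conditioned on $\{Y\in U,Z\in V\}$. Since $D(Q'_Y\|Q_Y)\ge-\log Q_Y(U)$, and similarly for $Z$, we obtain
\begin{equation}
Q\{Y\in U,Z\in V\}\le Q_Y(U)^\alpha\,Q_Z(V)^\beta\qquad\text{for all }U,V.
\label{eq:twoset}
\end{equation}

\smallskip
{\it Bound on the total sensitivity:} Define on $\{0,1\}^N$ the functions
\begin{align*}
F(y)&=P\{X\in A\mid Y=y\}, & G(y)&=F(y)u(y)^\alpha,\\
H(z)&=\E_P[G(Y)\mid Z=z], & R(y)&=\E_P[v(Z)^\beta\mid Y=y].
\end{align*}
The functions $u,v,F,G,H$ are positive on $A$ and zero elsewhere, and $R$ is positive. Summing~\eqref{eq:lagrange} gives $u=\kappa GR$ and $v=\kappa v^\beta H$. Therefore
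\begin{equation}
G=F^{1/(1-\alpha)}(\kappa R)^{\alpha/(1-\alpha)},\qquad v=(\kappa H)^{1/(1-\beta)}.
\label{eq:fixed}
\end{equation}
Also, for $y,z\in A$, we have $Q(y|z)=P(y|z)G(y)/H(z)$ and $Q(z|y)=P(z|y)v(z)^\beta/R(y)$.

For a nonnegative function $g$ that is positive on $A$, and for $y\in A$, let
\[
\Delta_ig(y)=\max\Bigl\{0,\ 1-\frac{g(y\setminus\{i\})}{g(y)}\Bigr\}\in[0,1].
\]
This is zero if $i\notin y$. It satisfies $\Delta_i(gg')\le\Delta_ig+\Delta_ig'$ and $\Delta_i(g^a)\le\max\{a,1\}\Delta_ig$ for $a>0$. Let $\|\Delta g\|^2=\sum_i\E_Q[(\Delta_ig)^2]$, where $F,G,R$ are evaluated at $Y$ and $H$ is evaluated at $Z$.

For $i\in z\in A$,
\[
Q\{i\notin Y\mid Z=z\}=P\{i\notin Y\mid Z=z\}\,\frac{H(z\setminus\{i\})}{H(z)},\qquad P\{i\notin Y\mid Z=z\}\ge2\eta.
\]
The conditional law $P_{Y|Z=z}$ is a product measure. Superadditivity of relative entropy and Pinsker's inequality thus give
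\[
D(Q_{Y|Z=z}\|P_{Y|Z=z})\ge8\eta^2\sum_i(\Delta_iH(z))^2.
\]
The same argument applies to $X$ given $Y$, with $F$ in place of $H$. Averaging under $Q$,
\begin{equation}
\|\Delta H\|^2\le\frac{D(Q\|P)}{8\eta^2},\qquad\|\Delta F\|^2\le\frac{D(Q\|P)}{8\eta^2}.
\label{eq:pinsker}
\end{equation}

Next, for $i\in z\in A$, we have $H(z\setminus\{i\})=\E_P[G(Y\setminus\{i\})\mid Z=z]$. Hence
\begin{equation}
\Delta_iH(z)\le\E_Q[\Delta_iG(Y)\mid Z=z].
\label{eq:HG}
\end{equation}
Similarly, let $i\in y\in A$. Under $P$, the law of $Z$ given $Y=y\setminus\{i\}$ is obtained from its law given $Y=y$ by deleting $i$ with a fixed probability. Since $\beta/(1-\beta)\le1$, this and~\eqref{eq:fixed} give
\[
\Delta_iR(y)\le\E_Q[\Delta_i(v^\beta)(Z)\mid Y=y]\le\E_Q[\Delta_iH(Z)\mid Y=y].
\]
By Jensen's inequality, $\|\Delta R\|\le\|\Delta H\|$. By~\eqref{eq:fixed}, $\Delta_iG\le2.1\,\Delta_iF+1.1\,\Delta_iR$. Combining these bounds with~\eqref{eq:pinsker} and~\eqref{eq:D},
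\begin{equation}
\|\Delta G\|^2\le16\cdot\frac{D(Q\|P)}{8\eta^2}\le\frac{40K}{\eta^3}.
\label{eq:G}
\end{equation}

\smallskip
{\it Choice of the coordinates:} Let
\[
U_i=\{y\in A:\Delta_iG(y)\ge\eta/2\},\qquad V_i=\{z\in A:\Delta_iH(z)\ge\eta\}.
\]
By~\eqref{eq:G}, $\sum_iQ_Y(U_i)\le160K/\eta^5$. By~\eqref{eq:HG}, $Q\{Y\in U_i\mid Z=z\}\ge\eta/2$ for every $z\in V_i$. Now~\eqref{eq:twoset} gives $(\eta/2)Q_Z(V_i)\le Q_Y(U_i)^\alpha Q_Z(V_i)^\beta$. Since $1/(1-\beta)\le2$ and $\alpha/(1-\beta)\ge1+\sigma$,
\[
Q_Z(V_i)\le\frac4{\eta^2}\,Q_Y(U_i)^{1+\sigma}.
\]
Let $B=K/\eta^{11}$, which is at least $2560K/\eta^7$, and let $T=\{i:Q_Y(U_i)>B^{-1/\sigma}\}$. Then $|T|\le B^{1+1/\sigma}\le m$ and
\begin{equation}
\sum_{i\notin T}Q_Z(V_i)\le\frac4{\eta^2}\cdot\frac1B\cdot\frac{160K}{\eta^5}\le\frac14.
\label{eq:V}
\end{equation}

\smallskip
{\it Coupling with the uniform measure:} If $i\in z$ and $z\in A\setminus V_i$, then by~\eqref{eq:fixed},
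\[
\frac{Q_Z(z\setminus\{i\})}{Q_Z(z)}\ge\frac{1/2+\eta}{1/2-\eta}\,(1-\eta)^2\ge1.
\]
Hence, given all coordinates of $Z$ other than $Z_i$, the event $\{Z_i=1,Z\notin V_i\}$ has $Q$-probability at most $1/2$. With $Z^{i-1}=(Z_1,\ldots,Z_{i-1})$, it follows that
\[
p_i:=Q\{Z_i=1\mid Z^{i-1}\}\le\frac12+Q\{Z\in V_i\mid Z^{i-1}\}.
\]
Let $\xi_1,\ldots,\xi_N$ be independent and uniform on $[0,1]$. Generate $Z\sim Q_Z$ and $W\sim\mu_{1/2}$ in order, setting $Z_i=1$ if $\xi_i\le p_i$ and $W_i=1$ if $\xi_i\le1/2$. Then $\P\{Z_i>W_i\}\le Q_Z(V_i)$. By~\eqref{eq:V}, $Z\subseteq W\cup T$ with probability at least $3/4$. Since $Z\in A$ always and $A$ is increasing, the lemma follows.
\end{IEEEproof}

Lemma~\ref{lem:fix} yields only a constant probability of success. The second lemma turns this into a failure probability of $e^{-K}$ by playing the two targets against each other. This is where the target is left free.

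\begin{lemma}
\label{lem:game}
Let $\eta,K,m$ be as in Lemma~\ref{lem:fix}, and let $g:\{0,1\}^N\to\{0,1\}$ be nondecreasing. There is a set $T$ with $|T|\le4m^2\log(N+1)$ such that
\begin{equation}
\mu_{1/2-3\eta}\{x:g(x\setminus T)=1\}<e^{-K}\quad\text{or}\quad\mu_{1/2+3\eta}\{x:g(x\cup T)=0\}<e^{-K}.
\label{eq:either}
\end{equation}
\end{lemma}

\begin{IEEEproof}
For $W\sim\mu_{1/2}$, define the payoff
\[
M(T_1,T_0)=\P\{g((W\cup T_1)\setminus T_0)=1\}.
\]
It is nondecreasing in $T_1$ and nonincreasing in $T_0$.

Suppose that the lemma is false, and let $|T|\le4m^2\log(N+1)$. Then Lemma~\ref{lem:fix} applies to both of the increasing sets $\{x:g(x\setminus T)=1\}$ and $\{x:g(([N]\setminus x)\cup T)=0\}$. Neither depends on the coordinates in $T$, so the resulting sets $T'$ and $T''$ can be taken disjoint from $T$. They have size at most $m$ and satisfy
\begin{equation}
M(T',T)\ge3/4,\qquad M(T,T'')\le1/4.
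\label{eq:reply}
\end{equation}

Consider the zero-sum game with payoff $M$ in which each side chooses a set of size at most $m$. Each side has at most $(N+1)^m$ pure strategies. We sample from an optimal mixed strategy, as in~\cite{Althofer,LY}.

If the value is at least $1/2$, there is a random set $T_1$ with $\E[M(T_1,T_0)]\ge1/2$ for every pure strategy $T_0$. Thus $M(T_1,T_0)>1/4$ with probability at least $1/3$. Draw $s=\lceil3m\log(N+1)\rceil$ independent copies of $T_1$. Since $(N+1)^m(2/3)^s<1$, there is a realization in which, against every $T_0$, some copy has payoff greater than $1/4$. The union $T$ of the copies has size at most $sm\le4m^2\log(N+1)$. By monotonicity, $M(T,T_0)>1/4$ for all $|T_0|\le m$, which contradicts~\eqref{eq:reply}.

If the value is less than $1/2$, the same argument for the other side gives a set $T$ within the same size bound such that $M(T_1,T)<3/4$ for all $|T_1|\le m$. This also contradicts~\eqref{eq:reply}.
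\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:upper}]
Write $\e=\e_q(n,k)\le1/2$ and assume $\e>0$. By Lemma~\ref{lem:monotone}, $\e$ is attained by a nondecreasing $f$.

For every $|S|=k$, some honest word secures $1$, and by monotonicity the word $(q,\ldots,q)$ does. Hence $f(y)=1$ whenever at least $n-k$ entries of $y$ equal $q$. The coalition can supply $k$ such entries. An honest word can therefore secure $0$ only if it has fewer than $n-2k$ of them, which proves~\eqref{eq:binomial}.

To prove~\eqref{eq:main}, we encode each message by bits. Binary expansions were used for such reductions in~\cite{BKKKL}, and an encoding is also a key step in~\cite{CG}; see also~\cite{Fr26}. Let $\eta=\delta/56$ and $r=\lceil\log_2(1/\eta)\rceil$. For $x\in\{0,1\}^r$, let $\tau(x)=\sum_j2^{-j}x_j$.

If $x$ is uniform, the cdf of $\tau(x)$ is everywhere within $2^{-r}\le\eta$ of the uniform cdf on $[0,1]$. Whether $\tau(x)\le t$ is decided by comparing $x$ with the binary digits of $t$ up to the first disagreement. For uniform $x$, this reads bit $j$ with probability at most $2^{1-j}$. Coupling bit by bit, a change of bias by $3\eta$ thus changes the cdf by at most $6\eta$. By the quantile coupling, for $x\sim\mu_{1/2\pm3\eta}$ there is a uniform $\xi\in[0,1]$ with $|\tau(x)-\xi|\le7\eta$.

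Let $\langle t\rangle=\min\{q,\max\{1,\lceil qt\rceil\}\}$ and define the nondecreasing map
\[
\psi(x)=\Bigl\langle\frac{\tau(x)-7\eta}{1-14\eta}\Bigr\rangle.
\]
Under the coupling,
\begin{equation}
\Bigl\langle\frac{\xi-14\eta}{1-14\eta}\Bigr\rangle\le\psi(x)\le\Bigl\langle\frac{\xi}{1-14\eta}\Bigr\rangle.
\label{eq:sandwich}
\end{equation}
The left side is the message of a player who, with probability $14\eta=\delta/4$, joins the coalition and sends $1$, and who otherwise is honest. The right side is the same with $q$ in place of $1$.

Let $N=nr$, $g=f(\psi(\cdot),\ldots,\psi(\cdot))$, and $K=\log(2/\e)>1$. Consider any set $T$ of at most $k/2$ of the $N$ bits. Form a coalition from the players who own a bit in $T$ and the players who join at random. By Markov's inequality, it has at most $k$ members with probability at least $1/2$. Against each such coalition, the honest players secure either outcome with probability at least $\e$. By~\eqref{eq:sandwich} and monotonicity, both probabilities in~\eqref{eq:either} are therefore at least $\e/2=e^{-K}$.

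Lemma~\ref{lem:game} now implies $4m^2\log(N+1)>k/2$. By~\eqref{eq:m},
\[
\log\frac2\e>\eta^{11}\Bigl(\frac{k}{8\log(nr+1)}\Bigr)^{\eta/42}.
\]
Take $C=2\times10^5$ and $c=10^{-4}$. For $\delta\ge C\log\log n/\log n$, we have $\eta\ge1/\log n$, and the fraction in parentheses is at least $\sqrt n$. Thus
\[
\log\frac2\e>(\log n)^{-11}\,n^{\delta/4704}\ge2n^{c\delta},
\]
which proves~\eqref{eq:main}.
\end{IEEEproof}

The upper and lower bounds together locate a transition at $\delta_q=(q-1)/(2q-1)$, which is the solution of $(1-\delta)/q=1-2\delta$.

\begin{theorem}
\label{thm:threshold}
Fix $q\ge2$ and $0<\delta<1/2$, and let $K_n=-\log\e_q(n,\lfloor\delta n\rfloor)$.
\begin{enumerate}
\item If $\delta<\delta_q$, then $K_n=\Omega(n^{c\delta})$ and $K_n=O(\min\{n^{9\delta}\log^4n,\sqrt n\})$.
\item If $\delta=\delta_q$, then $K_n=\Omega(n^{c\delta})$ and $K_n=O(n^{3/4})$.
\item If $\delta>\delta_q$, then
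\[
\lim_{n\to\infty}\frac{K_n}n=(1-\delta)\,d\Bigl(\frac{1-2\delta}{1-\delta}\,\Big\|\,\frac1q\Bigr)>0.
\]
\end{enumerate}
\end{theorem}

\begin{IEEEproof}
The bounds $K_n=\Omega(n^{c\delta})$ follow from~\eqref{eq:main}. If $\delta<\delta_q$, take $\gamma$ to be a small constant in Theorem~\ref{thm:tournament}. The binomial probability tends to one, so $K_n=O(\sqrt n)$. The other term in the minimum matters only for $\delta<1/18$, where Theorem~\ref{thm:tribes} applies.

If $\delta\ge\delta_q$, take $\gamma=n^{-1/8}$, so that $q^{-m}=\exp(-O(n^{3/4}))$ in~\eqref{eq:tournament}. For integers $0\le j\le\ell p$, we have the standard estimates
\[
\frac{e^{-\ell d(j/\ell\|p)}}{\ell+1}\le\P\{\Bin(\ell,p)\le j\}\le e^{-\ell d(j/\ell\|p)}.
\]
At $\delta=\delta_q$, the divergence arising from~\eqref{eq:tournament} is $O(\gamma^2)$, which gives the second claim. For $\delta>\delta_q$, the exponents of~\eqref{eq:tournament} and~\eqref{eq:binomial} both converge to the stated limit.
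\end{IEEEproof}

\begin{remark}
Since $\delta_2=1/3$, the free-target form of Chor's conjecture holds for $\delta>1/3$ and fails for $\delta\le1/3$. By Remark~\ref{rem:balanced}, the counterexamples can be taken exactly balanced. Below the threshold, Theorem~\ref{thm:threshold} determines $\log K_n/\log n$ only up to an absolute constant factor. We do not know its limit.
\end{remark}

The bounds also determine the order of the coalition size needed for a given failure probability.

\begin{theorem}
\label{thm:size}
Let $\log^5n\le\log(1/\e)\le n$. The least $k$ such that every protocol $f:[q]^n\to\{0,1\}$ has a coalition of size $k$ that forces some outcome with probability at least $1-\e$ is
\[
\Theta\Bigl(\frac{n\log\log(1/\e)}{\log n}\Bigr),
\]
where the implied constants do not depend on $q$ or $\e$.
\end{theorem}

\begin{IEEEproof}
Let $K=\log(1/\e)$ and $C_3=\max\{C,1/c\}$. By~\eqref{eq:main}, any $k\ge C_3n\log K/\log n$ suffices. If this quantity exceeds $n$, then $k=n$ suffices. Conversely, suppose $k\le n\log K/(90\log n)$. Then $k\le n/4$, and Theorem~\ref{thm:tribes} gives
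\[
-\log\e_q(n,k)\le C_1K^{1/10}\log^4n\le C_1K^{9/10}<K.
\]
Hence $k$ players do not suffice.
\end{IEEEproof}

\begin{example}
Let $q=2$. Against $0.4n$ players, majority voting secures each outcome with probability $e^{-(a+o(1))n}$, where $a=0.6\,d(1/6\|1/2)\approx0.146$. By Theorem~\ref{thm:threshold}, the best possible exponent is $0.6\,d(1/3\|1/2)\approx0.034$. Against $0.3n$ players, majority has exponent $0.7\,d(2/7\|1/2)\approx0.066$, whereas the tournament protocol secures each outcome with probability $e^{-O(\sqrt n)}$.
\end{example}

\appendices

\section{Reduction to monotone protocols}
\label{app:monotone}

Fix a coordinate $i$, and sort the values of $f$ into nondecreasing order along every line in direction $i$. We show that no $P_b(f,S)$ decreases.

If $i\in S$ and $x$ secures $b$, then $\{(x,z):z\in[q]^S\}$ is a union of lines in direction $i$ on which $f$ equals $b$. So $x$ still secures $b$ after sorting.

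If $i\notin S$, fix the other honest messages, and suppose that $t$ values of $x_i$ secure $b$. For every $z$, the corresponding line contains the value $b$ at least $t$ times. After sorting, the $t$ largest values of $x_i$ secure $b$ if $b=1$, and the $t$ smallest do if $b=0$.

Each sorting that changes $f$ increases $\sum_yf(y)\sum_iy_i$. Repeated sorting therefore ends with a nondecreasing function, which proves Lemma~\ref{lem:monotone}.

\section{Proof of the entropy inequality}
\label{app:hyper}

Let $g=\sum_I\hat g(I)\chi_I$ be the orthonormal Fourier expansion of a real function under $\mu_p$, where $p\le1/2$. The general hypercontractivity theorem~\cite[Ch.~10]{OD} states that for $t>2$ and $0\le\rho\le(t-1)^{-1/2}p^{1/2-1/t}$,
\[
\sum_I\rho^{2|I|}\hat g(I)^2\le\|g\|_{t/(t-1)}^2.
\]
Take $p=1/2-2\eta\ge1/4$ and $t=2+\eta/2$. Then $\rho^2=1-\eta$ is admissible, since
\[
(t-1)^{-1}p^{1-2/t}\ge e^{-\eta/2}\,4^{-\eta/4}\ge1-\eta.
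\]
Also $(t-1)/t\ge a$, where $a=1/2+\eta/9$.

Under $P$, we can write $Z=Y\cup\Gamma$, where $\Gamma\sim\mu_\lambda$ is independent of $Y$ and $\lambda=\eta/(1/2+2\eta)\ge\eta$. Thus $Z$ is a function of $(\Gamma,Y\setminus\Gamma)$, and
\[
\bigl\|\E_P[g(Y)\mid Z]\bigr\|_2^2\le\bigl\|\E_P[g(Y)\mid\Gamma,Y\setminus\Gamma]\bigr\|_2^2=\sum_I(1-\lambda)^{|I|}\hat g(I)^2\le\|g\|_{1/a}^2.
\]
By the Cauchy--Schwarz inequality, $\E_P[g(Y)h(Z)]\le\|g\|_{1/a}\|h\|_2$.

We pass to relative entropy in the usual way (cf.~\cite{Nair}). Choose $g=(Q_Y/P_Y)^a$ and $h=(Q_Z/P_Z)^{1/2}$, so that both norms equal one. By Jensen's inequality,
\[
aD(Q_Y\|P_Y)+\frac12D(Q_Z\|P_Z)-D(Q\|P)=\E_Q\Bigl[\log\frac{ghP}{Q}\Bigr]\le\log\E_P[gh]\le0.
\]
This is~\eqref{eq:hyper}.

\begin{thebibliography}{99}

\bibitem{BL} M.~Ben-Or and N.~Linial, ``Collective coin flipping,'' in \emph{Randomness and Computation} (Advances in Computing Research, vol.~5). JAI Press, 1989, pp.~91--115.

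\bibitem{KKL} J.~Kahn, G.~Kalai, and N.~Linial, ``The influence of variables on Boolean functions,'' in \emph{Proc. 29th IEEE Symp. Found. Comput. Sci.}, 1988, pp.~68--80.

\bibitem{Fr04} E.~Friedgut, ``Influences in product spaces: KKL and BKKKL revisited,'' \emph{Combin. Probab. Comput.}, vol.~13, pp.~17--29, 2004.

\bibitem{CG} E.~Chattopadhyay and M.~Gurumukhani, ``A resolution of Friedgut's conjecture on influential coalitions,'' arXiv:2609.16401, 2026.

\bibitem{Fr26} E.~Friedgut, ``Small influential coalitions in $[0,1]^n$ via the junta theorem,'' arXiv:2610.03086, 2026.

\bibitem{BKK} J.~Bourgain, J.~Kahn, and G.~Kalai, ``Influential coalitions for Boolean functions I: Constructions,'' \emph{Theory Comput.}, vol.~20, no.~4, pp.~1--13, 2024. Earlier, longer version: arXiv:1409.3033.

\bibitem{BKKKL} J.~Bourgain, J.~Kahn, G.~Kalai, Y.~Katznelson, and N.~Linial, ``The influence of variables in product spaces,'' \emph{Israel J. Math.}, vol.~77, pp.~55--64, 1992.

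\bibitem{AL} M.~Ajtai and N.~Linial, ``The influence of large coalitions,'' \emph{Combinatorica}, vol.~13, no.~2, pp.~129--145, 1993.

\bibitem{BGP} L.~A. Bassalygo, S.~I. Gelfand, and M.~S. Pinsker, ``Coding for channels with localized errors,'' in \emph{Proc. 4th Joint Swedish--Soviet Int. Workshop Inf. Theory}, 1989.

\bibitem{ABP} R.~Ahlswede, L.~A. Bassalygo, and M.~S. Pinsker, ``On the Hamming bound for nonbinary localized-error-correcting codes,'' \emph{Probl. Inf. Transm.}, vol.~35, no.~2, pp.~117--124, 1999.

\bibitem{GP} S.~I. Gelfand and M.~S. Pinsker, ``Coding for channel with random parameters,'' \emph{Probl. Control Inf. Theory}, vol.~9, no.~1, pp.~19--31, 1980.

\bibitem{Erdos} P.~Erd\H{o}s, ``On a problem in graph theory,'' \emph{Math. Gazette}, vol.~47, pp.~220--223, 1963.

\bibitem{Harris} T.~E. Harris, ``A lower bound for the critical probability in a certain percolation process,'' \emph{Proc. Cambridge Philos. Soc.}, vol.~56, pp.~13--20, 1960.

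\bibitem{KK} J.~Kahn and G.~Kalai, ``Thresholds and expectation thresholds,'' \emph{Combin. Probab. Comput.}, vol.~16, pp.~495--502, 2007.

\bibitem{KLLM} P.~Keevash, N.~Lifshitz, E.~Long, and D.~Minzer, ``Hypercontractivity for global functions and sharp thresholds,'' arXiv:1906.05568, 2019.

\bibitem{Althofer} I.~Alth\"ofer, ``On sparse approximations to randomized strategies and convex combinations,'' \emph{Linear Algebra Appl.}, vol.~199, pp.~339--355, 1994.

\bibitem{LY} R.~J. Lipton and N.~E. Young, ``Simple strategies for large zero-sum games with applications to complexity theory,'' in \emph{Proc. 26th ACM Symp. Theory Comput.}, 1994, pp.~734--740.

\bibitem{OD} R.~O'Donnell, \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.

\bibitem{Nair} C.~Nair, ``Equivalent formulations of hypercontractivity using information measures,'' in \emph{Proc. Int. Zurich Seminar Commun.}, 2014.

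\end{thebibliography}

\end{document}
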